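\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{re}[theorem]{Remark}
\newenvironment{remark}{\begin{re}\em}{\end{re}}
\newcommand\proof{\noindent{\bf Proof.\ }}
\newcommand\qed{\hspace*{\fill}Q.E.D.\vskip12pt}
\newcommand\sO{{\cal O}}
\newcommand\sL{{\cal L}}
\newcommand\PP{{\mathbb P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Lefschetz Theorems for Submanifolds\\ of Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
This article asks how much of a complex projective manifold $V$ can be recovered from a submanifold $X$ of codimension two and dimension $n\ge2$. The model case is $V=\PP^{n+2}$. There every meromorphic function near $X$ is rational, the preimage of $X$ in every irreducible cover is connected, and any two such submanifolds meet \cite{HM,FH}. It is an old problem (see \cite{Ha2,FL}) to extend these statements to other ambient manifolds.

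If $V$ has Picard number one, their analogues for divisors hold because every nonzero effective divisor is ample. Nothing comparable is available in codimension two, where the normal bundle may have negative degree. We show that the statements are nevertheless true in every such $V$, with finitely many exceptional families.

\begin{theorem}\label{main}
Let $V$ be a projective manifold of Picard number one and dimension $n+2\ge4$, and let $H$ be an ample divisor. There is a number $d_0$ such that every connected submanifold $X\subset V$ of codimension two with $X\cdot H^n\ge d_0$ has the following properties:
\begin{enumerate}
\item $\pi_1(X)\to\pi_1(V)$ is surjective;
\item $X$ is G3 in $V$, and every meromorphic function on a connected neighborhood of $X$ extends to $V$;
\item $f^{-1}(X)$ is connected for every proper surjective morphism $f$ from an irreducible variety to $V$;
\item $X$ meets every other such submanifold $Y$. In fact
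$$(X\cdot Y\cdot H^{n-2})\,(H^{n+2})\ge\delta\,(X\cdot H^n)(Y\cdot H^n)$$
with an absolute constant $\delta>0$.
\end{enumerate}
\end{theorem}

Here G3 means that every formal rational function along $X$ comes from a rational function on $V$. No assumption is made on the tangent bundle of $V$, on $H^4(V)$, or on the normal bundle of $X$. None of the hypotheses on Picard number, dimension and degree can be dropped (\ref{examples}). We do not compute $d_0$.

The earlier results known to us are of two kinds. In the first, $V$ is homogeneous; see, e.g., \cite{Fa,So,AC,Pe}. In the second, the normal bundle is assumed positive. If it is ample, the formal rational functions form a finite extension of the function field of $V$ \cite{Ha1}, and the image of $\pi_1(X)$ has finite index \cite{NR}.

That smoothness and large degree can take the place of positivity was discovered by Ellingsrud and Peskine \cite{EP}, who bounded the degree of smooth surfaces in $\PP^4$ not of general type. Ciliberto and Di Gennaro \cite{CD} extended this to fourfolds of Picard number one. We use their lower bound for the self-intersection and the same division into two cases. The Miyaoka--Yau inequality is used in this setting in \cite{BCD}.

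Our proof counts sections on the formal neighborhood of $X$. A single function which does not extend to $V$ would double their number, so we must show that they grow {\em less than twice} as fast as the sections on $V$. The new ingredient is an estimate for this growth in terms of the second Chern class of the normal bundle (\ref{basic}). A plane in a quadric fourfold attains the constant $2$ in that estimate. The Miyaoka--Yau inequality keeps surfaces of large degree away from this extreme case.

\section{Preliminaries}
Let $E$ be a vector bundle on a projective manifold $X$ with a very ample divisor $H$, and write $E(m)=E\otimes\sO(mH)$. We set
$$\phi_E(m)=\sum_{k\ge0}h^0\bigl(X,S^kE^*\otimes\sO(m)\bigr).$$
If $X$ is a surface and $E$ has rank two, we set
$$I(E)=\limsup_{m\to\infty}\ 24\,\phi_E(m)/m^4 .$$
We denote by $I_t(E)$ the same upper limit with the sum restricted to $k\le tm$. Finally $x_+=\max(x,0)$.

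The first lemma is the usual expansion in powers of the ideal of $X$; compare \cite{Ha1} and \cite[Theorem 2.1]{PSS}.

\begin{lemma}\label{series}
Let $X\subset V$ be a connected submanifold with normal bundle $N$. Let $\sL$ be a line bundle on a connected neighborhood of $X$, or on the formal completion along $X$. Then there is an integer $m_0$ with $h^0(\sL(m))\le\phi_N(m+m_0)$ for all $m$.
\end{lemma}
\proof Filter the sections by their order along $X$. The filtration is separated and its $k$-th quotient embeds in $H^0(S^kN^*\otimes\sL_X(m))$. Choose $m_0$ such that $\sL_X\subset\sO_X(m_0)$. \qed

In the next two lemmas $E$ has rank two on a smooth surface $S$, and $d=H^2$. The first is an estimate of Le Potier--Simpson type.

\begin{lemma}\label{curve}
Suppose that on some smooth curve $C\in|H|$ the bundle $E$ is an extension of line bundles of degrees $\mu_1d$ and $\mu_2d$. Then
$$I_t(E)\le12d\iint_{u_i\ge0,\ u_1+u_2\le t}(1-\mu_1u_1-\mu_2u_2)_+^2\,du_1du_2 .$$
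If $\mu_1,\mu_2>0$, then $\phi_E(m)=0$ for $m<0$ and $I(E)\le d/\mu_1\mu_2$.
\end{lemma}
\proof We have $h^0(S,S^kE^*(m))\le\sum_{j\le m}h^0(C,S^kE^*(j))$. On $C$ the bundle $S^kE^*(j)$ is filtered by line bundles of degrees $d(j-k_1\mu_1-k_2\mu_2)$ with $k_1+k_2=k$. A line bundle of degree $y\ge0$ has at most $y+1$ sections. Hence
$$h^0(S,S^kE^*(m))\le\frac d2\sum_{k_1+k_2=k}(m+2-k_1\mu_1-k_2\mu_2)_+^2 .$$
Summing over $k$ gives both estimates. If $\mu_i>0$ and $m<0$, all the degrees are negative. \qed

Let $P\to S$ be the bundle of lines in $E$ and $\zeta$ the dual of the tautological subbundle. Thus $H^0(P,k\zeta+mH)=H^0(S,S^kE^*(m))$.

\begin{lemma}\label{vanish}
If $E$ is spanned and $H^0(S^kE^*(m))\ne0$, then $k\,c_2(E)\le m\,c_1(E)\cdot H$.
\end{lemma}
\proof The tautological quotient $\xi=c_1(E)+\zeta$ is spanned. We have $\zeta\cdot\xi^2=-c_2(E)$ and $H\cdot\xi^2=c_1(E)\cdot H$. Intersect the effective divisor $k\zeta+mH$ with $\xi^2$. \qed

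\section{The basic estimate}
All our results rest on the following estimate. We make no attempt to obtain a good value of $\delta$.

\begin{theorem}\label{basic}
There is an absolute constant $0<\delta<\frac12$ with the following property. Let $S$ be a smooth surface, $H$ very ample and $d=H^2$. Let $E$ be a bundle of rank two such that $E(-1)$ is spanned and
$$(c_1(E)\cdot H)^2\ge\tfrac{36}{25}\,d\,c_2(E).$$
Then $I(E)\,c_2(E)\le(2-2\delta)\,d^2$.
\end{theorem}

The proof needs two lemmas of linear algebra. Let $U$ be a hermitian vector space of dimension two. Normalize Lebesgue measure $dv$ so that the ball $|v|^2\le r$ has volume $6r^2$. In orthonormal coordinates, its image under $u_i=|v_i|^2$ is $12\,du_1du_2$.

Given linear maps $\varphi_l:U\to{\mathbb C}^2$, consider the hermitian $2\times2$ matrix
$$A(v)=\sum_l\varphi_l(v)\varphi_l(v)^*=\sum_{i,j}v_i\bar v_jA_{ij}.$$
Let $\langle\ ,\ \rangle$ be the symmetric bilinear form on matrices with $\langle M,M\rangle=\det M$. We assume that $a(v)=\tr A(v)$ is positive definite, with eigenvalues $a_1\ge a_2$, and that in an orthonormal basis
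$$\langle A_{11},A_{22}\rangle-\langle A_{12},A_{21}\rangle=1.\eqno(*)$$
Put $\psi(v)=\det(1-A(v))$ if $A(v)<1$, and $\psi(v)=0$ otherwise. Note that $\psi\ge(1-a)_+$. Let $J=\int_U\psi\,dv$.

\begin{lemma}\label{point}
We have $a_1a_2\ge1$ and $J\le2$. If $a_1a_2>1.005$, then $J\le2-2\cdot10^{-4}$.
\end{lemma}
\proof We pass to a basis which is orthonormal for $a$, and write $\av$ for the average over the sphere $a=1$. The left side of $(*)$ becomes $1/a_1a_2$. Put $p=4\det A$ and $w=\av p\in[0,1]$. Since
$\av(v_i\bar v_jv_k\bar v_l)=(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})/6$
and $\tr(A_{11}+A_{22})=2$, we obtain
$$\frac1{a_1a_2}=\det(A_{11}+A_{22})-3\av\det A\le1-\tfrac34w .\eqno(1)$$

At a point of the sphere let $x\ge\frac12$ and $1-x$ be the eigenvalues of $A$, so $p=4x(1-x)$. The radial integral of $\psi$ is
$$12\int_0^{1/x}r(1-rx)(1-r(1-x))\,dr=\frac{3x-1}{x^3}\le2+\tfrac34p+\tfrac54p^2 .$$
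For the last inequality observe that
$$\frac{3x-1}{x^3}-2-\tfrac34p=\frac{p^2}{16}\cdot\frac{3x^3+3x^2+x-1}{x^5}.$$
The last fraction equals $20$ at $x=\frac12$ and decreases on $[\frac12,1]$.

By the Cauchy--Binet formula $p=\sum|q_l|^2$ with quadratic forms $q_l$. Each quadratic form is unitarily equivalent to some $q=\alpha v_1^2+\beta v_2^2$ with $\alpha,\beta\ge0$, and then
$$\av|q|^4=\tfrac15(\alpha^4+\beta^4)+\tfrac2{15}\alpha^2\beta^2\le\tfrac95(\av|q|^2)^2 .$$
The triangle inequality in $L^2$ gives $\av p^2\le\frac95w^2$. Therefore
$$a_1a_2J\le2+\tfrac34w+\tfrac94w^2.\eqno(2)$$
Multiplying (1) and (2),
$$J\le2-\tfrac34w+\tfrac{27}{16}w^2(1-w)\le2-\tfrac{21}{64}w .$$
This proves the last assertion too when $w\ge10^{-3}$. For smaller $w$ it follows from (2). \qed

For $\mu\ge\frac65$ put $\tau=10^{-6}$ if $\mu\le200$, and $\tau=\mu/6$ otherwise. Define
$$J'=\int_{|v|^2\le\tau}\psi\,dv,\qquad J''=\int_{|v|^2\ge\mu}\psi\,dv,$$
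$$F=12\iint_{u_i\ge0,\ u_1+u_2\le\tau}(1-\mu u_1)_+^2\,du_1du_2 .$$

\begin{lemma}\label{gap}
$J-J''+10^{-4}(F-J')\le2-10^{-23}$.
\end{lemma}
\proof We have $F\le\min(6\tau^2,4\tau/\mu)\le\frac23$. So we are done whenever $J-J''\le2-2\cdot10^{-4}$. By (\ref{point}) we may therefore assume $a_1a_2\le1.005$. Choose orthonormal coordinates with $a=a_1u_1+a_2u_2$. For $r\ge0$,
$$\int_{u_2\ge r}(1-a)_+\,dv=\frac2{a_1a_2}(1-a_2r)_+^3 .\eqno(3)$$
If $a_2\mu<0.95$, this gives $J''\ge2\cdot10^{-4}$. So we may also assume $a_2\mu\ge0.95$, and it remains to show $J'-F\ge10^{-19}$.

Suppose $\mu\le200$. We have $a_1\le1.06\,\mu$ and $a_2\le1.003$, hence $2\mu-a_1-a_2\ge0.1$. Integrating $1-a-(1-\mu u_1)^2$ over $|v|^2\le\tau$ gives
$$J'-F\ge2(2\mu-a_1-a_2)\tau^3-\mu^2\tau^4\ge(0.2-0.04)\,10^{-18}.$$

Suppose $\mu>200$. As $a_1\ge1$, we have $u_1\le1$ on the support of $(1-a)_+$. The part of this support with $u_2\le\tau-1$ thus lies in the ball $|v|^2\le\tau$. Moreover $a_2(\tau-1)\ge0.15$. By (3),
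$$J'\ge\frac2{1.005}\,(1-0.85^3)>\frac34\ge F+\frac1{12}.$$
\qed

\noindent{\bf Proof of (\ref{basic}).} We use Yau's theorem to reduce a cohomological inequality to a pointwise one, a device found in \cite{De2}.

Give $E(-1)$ a quotient metric of a trivial bundle, $\sO(1)$ the Fubini--Study metric, and $E$ the product metric $h$. For $v\in E_x$ let $\Theta(v)$ be the $(1,1)$-form $h(\frac i{2\pi}R_hv,v)$, where $R_h$ is the curvature. It is positive for $v\ne0$. It has the shape $\sum i\varphi_l(v)\wedge\overline{\varphi_l(v)}$ with $\varphi_l$ antilinear in $v$. The Chern forms of $E(-1)$ are nonnegative, so $c_2(E,h)$ is a volume form. Put
$$\gamma=\sqrt{c_2(E)/d},\qquad\mu=\frac{c_1(E)\cdot H}{\gamma d}\ge\frac65 .$$
By \cite{Ya} there is a K\"ahler form $\omega\in c_1(H)$ with $\gamma^2\omega^2=c_2(E,h)$. Let $A(v)$ be the matrix of $\Theta(v)/\gamma$ in a frame orthonormal for $\omega$. Then $(*)$ holds on the conjugate space of every fiber $E_x$. Thus $J,J',J''$ are functions on $S$. A bar will denote the mean with respect to $\omega^2/d$.

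For $t>0$, the curvature of $t\zeta+H$ at the point of $P$ given by a unit vector $v$ is the direct sum of $\omega-t\Theta(v)$ and $t$ times the Fubini--Study form of the fiber. Demailly's Morse inequality \cite{De1} bounds the volume of a line bundle by the integral of the top power of its curvature over the set where the curvature is positive. Here it reads
$$\vol(t\zeta+H)\le3t\int_S\Bigl(\av_{|v|^2=\gamma t}\psi\Bigr)\,\omega^2 .\eqno(4)$$
Moreover, for $0\le t_1<t_2$,
$$\limsup_m\frac{24}{m^4}\sum_{t_1m\le k\le t_2m}h^0(k\zeta+mH)\le4\int_{t_1}^{t_2}\vol(t\zeta+H)\,dt .\eqno(5)$$
To see this, choose $b>0$ with $\zeta+bH$ effective, fix a positive integer $q$, and put $l=\lceil m/q\rceil$. For $(j-1)l<k\le jl$ we have $h^0(k\zeta+mH)\le h^0(l(j\zeta+(q+b)H))$. Let $m\to\infty$, then $q\to\infty$, and use the continuity of the volume.

By (\ref{vanish}) only the terms with $\gamma k\le\mu m$ contribute to $\phi_E(m)$. By (4) and (5), those with $\tau m\le\gamma k\le\mu m$ contribute at most $d\gamma^{-2}(\bar J-\bar J'-\bar J'')$ to $I(E)$. Those with $\gamma k\le\tau m$ contribute at most $d\gamma^{-2}\bar J'$.

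The latter terms also contribute at most $d\gamma^{-2}F$. Indeed, on a smooth curve in $|H|$ the bundle $E$ has a section without zeros, so (\ref{curve}) applies with $\mu_1=\gamma\mu$ and $\mu_2=0$. Taking a convex combination of these two bounds, we get
$$I(E)\le d\gamma^{-2}\bigl(\bar J-\bar J''+10^{-4}(F-\bar J')\bigr).$$
Since $d\gamma^{-2}=d^2/c_2(E)$, we conclude by (\ref{gap}). \qed

\section{Surfaces of large degree}
From now on $V$ and $X$ are as in (\ref{main}). Replacing $H$ by a multiple, we assume that $H$ is very ample and $T_V(1)$ is spanned. Put $\sigma=H^{n+2}$ and $d=X\cdot H^n$.

Let $W\subset V$ be a general linear section of dimension four, and $S=X\cap W$. By the Lefschetz theorem $W$ has Picard number one. The normal bundle $N$ of $S$ in $W$ is the restriction of that of $X$ in $V$, so $N(1)$ is spanned. We set
$$E=N(2),\qquad e=c_1(E)\cdot H\ge2d .$$
The symbols $O$ and $o$ refer to $d\to\infty$. They, and all constants, depend only on $(V,H)$.

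\begin{lemma}[cf.\ \cite{CD}]\label{HR}
The class $p_S=[S]-\frac d\sigma H^2$ is primitive on $W$, and
$$c_2(E)\ge c_2(N)=S^2=\frac{d^2}\sigma+p_S^2\ge\frac{d^2}\sigma .$$
\end{lemma}
\proof The curve class $p_S\cdot H$ has degree zero. It is therefore numerically trivial, hence zero in rational cohomology. By the Hodge--Riemann relations the intersection form is positive definite on real primitive $(2,2)$-classes. Finally $c_2(E)=c_2(N)+2e-4d$. \qed

The aim of this section is the following result.

\begin{theorem}\label{surface}
If $d$ is large, then $\phi_N(m)=0$ for $m<0$ and
$$I(N)\cdot S^2\le(2-\delta)\,d^2 .$$
\end{theorem}

We treat separately the cases of small and large sectional genus.

\begin{lemma}\label{small}
There is a constant $0<\varepsilon<\frac12$ such that (\ref{surface}) holds whenever $e\le\varepsilon\,c_2(E)$.
\end{lemma}
\proof The class $K_W$ is numerically a fixed multiple of $H$. Also $c_2(W)\cdot S=O(d)$, since $0\le c_2\le c_1^2$ for the spanned bundle $T_V(1)|_S$. The normal sequence then gives
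$$K_S^2=c_1(E)^2+O(e),\qquad c_2(S)=c_1(E)^2-c_2(E)+O(e).$$
Every smooth projective surface satisfies $K_S^2\le3c_2(S)+4q(S)$. This is the Miyaoka--Yau inequality \cite{Mi,Ya} for surfaces of general type, and follows from the classification otherwise. The irregularity $q(S)$ is at most the sectional genus, which is $O(e)$. Hence $2c_1(E)^2\ge3c_2(E)-O(e)$, and by the Hodge index theorem
$$e^2\ge d\,c_1(E)^2\ge\bigl(\tfrac32-O(\varepsilon)\bigr)\,d\,c_2(E).$$
So (\ref{basic}) applies to $E$ if $\varepsilon$ is small.

Now $S^kN^*\otimes\sO(m)=S^kE^*\otimes\sO(m+2k)$. If this bundle has a nonzero section, (\ref{vanish}) shows that $0\le m+2k\le m/(1-2\varepsilon)$. Thus $\phi_N(m)=0$ for $m<0$, and $I(N)\le(1-2\varepsilon)^{-4}I(E)$. For small $\varepsilon$ the claim follows from (\ref{basic}) and (\ref{HR}). \qed

We fix this $\varepsilon$.

\begin{lemma}\label{hyp}
If $e>\varepsilon\,c_2(E)$ and $d$ is large, then $S$ lies on a prime divisor of $W$ of bounded degree.
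\end{lemma}
\proof A section of $E$ without zeros on a smooth hyperplane section lets us apply (\ref{curve}) to $N$ with $\mu_1=-2$ and $\mu_2=e/d-2$. By (\ref{HR}), $\mu_2\ge\varepsilon d/2\sigma$ for large $d$. With $t=\varepsilon/300$ we find
$$I_t(N)\le\frac{4dt(1+2t)^3}{\mu_2}\le\frac{216\,\sigma t}\varepsilon<\sigma .$$
Since $h^0(W,\sO(m))\sim\sigma m^4/24$, some divisor $G\in|mH|$ has multiplicity at least $tm$ along $S$.

The multiplier ideal $\cal J$ of $\frac2{tm}G$ is then contained in the ideal of $S$. By Nadel vanishing and Castelnuovo--Mumford regularity, ${\cal J}(K_W+lH)$ is spanned for $l>2/t+4$; see \cite[\S\S9.3, 9.4]{La}. Take a suitable component of the divisor of a nonzero section. \qed

The next lemma, in the spirit of \cite{EP,CD}, completes the proof of (\ref{surface}).

\begin{lemma}
If $S$ lies on a prime divisor $D\subset W$ of bounded degree, then (\ref{surface}) holds.
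\end{lemma}
\proof Write $D\equiv sH$, so that $1/\sigma\le s=O(1)$. Choose a resolution $\tilde D\to D$, isomorphic over the smooth locus, on which the image of $T_W\to\sO_D(D)$ becomes a line bundle $Q$. Suppressing pullbacks, we have $Q\equiv sH-B$ with $B$ effective and lying over the singular locus.

The pairs $(W,D)$ form a bounded family. By noetherian induction the resolutions can be taken in finitely many families as well. Since $H$ is big on $\tilde D$, there is a constant integer $c\ge4$ such that
\begin{enumerate}
\item $T_W(c-1)$ is spanned, so that $M=Q+cH$ and $M-H$ are nef;
\item $cH\pm K_{\tilde D}$ are linearly equivalent to effective divisors.
\end{enumerate}
For large $d$ the surface $S$ is not in the singular locus of $D$. Its strict transform $\tilde S$ is not a component of the divisors in (2), since their degrees are bounded.

Let $S'\to\tilde S$ be a resolution. On $S'$ we have an exact sequence of vector bundles
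$$0\to L\to N\to Q\to0 .$$
There $M$ is nef, $B$ is effective and $M+B\equiv(s+c)H$. So $M\cdot H$, $M^2$ and $M\cdot B$ are $O(d)$ on $S'$. The class $L+M=c_1(E)+(c-4)H$ is nef, whence $L\cdot B\ge-O(d)$. Therefore
$$\frac{d^2}\sigma\le S^2=L\cdot Q\le s\,L\cdot H+O(d).\eqno(6)$$

For a nef class $\beta$ on $\tilde D$, adjunction gives
$$K_S\cdot\beta\le K_{S'}\cdot\beta\le(K_{\tilde D}+\tilde S)\cdot\tilde S\cdot\beta .$$
Equality holds for $\beta=H$, because $\tilde S\to S$ is an isomorphism outside finitely many points of the smooth surface $S$. By property (2), $K_{\tilde D}\cdot\tilde S\cdot\beta=O(d)$ for $\beta=H$ and $\beta=M$. As $L=K_S-K_W-Q$, we obtain
$$L\cdot H=\tilde S^2H+O(d),\qquad L\cdot Q\le\tilde S^2Q+O(d).\eqno(7)$$

We now compute on $\tilde D$, where $H^3=s\sigma$. Put $x=(s\sigma/d)\tilde S$, so that $(x-H)H^2=0$. The Hodge index theorem gives $x^2H\le s\sigma$, while (6) and (7) give $x^2H\ge s\sigma-O(1/d)$. Consequently
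$$(x-H)^2H=o(1),\qquad L\cdot H=\frac{d^2}{s\sigma}+O(d),\qquad S^2=\frac{d^2}\sigma+O(d).$$
The form $(\alpha,\beta)\mapsto\alpha\beta H$ is negative semidefinite on the orthogonal complement of $H$, and $Q^2H$ and $QH^2$ are bounded. By the Cauchy--Schwarz inequality, $(x-H)QH=o(1)$.

The Hodge index theorem for the nef class $M$ reads $(x^2M)(H^2M)\le(xHM)^2$. Here $1\le H^2M=O(1)$ and $xHM=H^2M+o(1)$. Hence $x^2M\le H^2M+o(1)$, and subtracting $c\,x^2H$ gives
$$x^2Q\le H^2Q+o(1)=xHQ+o(1).$$
On the other hand $x^2Q\ge s^2\sigma-o(1)$ by (6) and (7). Thus $\tilde SHQ\ge sd-o(d)$.

On a general hyperplane section of $S$, the bundle $N$ is therefore an extension of line bundles of degrees at least $(1-o(1))sd$ and $(1-o(1))d^2/s\sigma$. By (\ref{curve}), $\phi_N(m)=0$ for $m<0$ and $I(N)\le(1+o(1))\sigma$. So $I(N)\cdot S^2\le(1+o(1))d^2$. \qed

\section{Main Results}
We choose $d_0$ such that (\ref{surface}) holds for $d\ge d_0$. In (\ref{growth})--(\ref{lef}) the submanifolds $X$ and $Y$ are connected, of codimension two and of degree at least $d_0$.

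\begin{theorem}\label{growth}
We have $X^2\cdot H^{n-2}\le(2-\delta)\,d^2/\sigma$ and
$$\limsup_m\ (n+2)!\,\phi_{N_{X|V}}(m)/m^{n+2}\le(2-\delta)\,\sigma .$$
\end{theorem}
\proof By (\ref{series}) on $W$ we have $\sigma\le I(N)$, and by (\ref{HR}) we have $d^2/\sigma\le S^2$. Inserting these in turn into (\ref{surface}), we get $S^2\le(2-\delta)d^2/\sigma$ and $I(N)\le(2-\delta)\sigma$.

For any bundle $G$ on a projective manifold and any smooth hyperplane section $Z$ we have $\phi_G(m)\le\sum_{j\le m}\phi_{G|Z}(j)$. Apply this $n-2$ times, noting that $\phi_N$ is nondecreasing and vanishes for $m<0$. \qed

\begin{theorem}\label{G3}
$X$ is G3 in $V$, and every meromorphic function on a connected neighborhood of $X$ is rational.
\end{theorem}
\proof Let $g$ be a formal rational function along $X$, or a meromorphic function near $X$. The local rings involved are regular, hence factorial, so the ideal of denominators of $g$ is invertible. Thus $g=a/b$ for sections $a,b$ of a line bundle $\sL$ as in (\ref{series}).

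If $g$ does not come from $V$, the sum
$$a\,H^0(V,\sO(m))+b\,H^0(V,\sO(m))\subset H^0(\sL(m))$$
is direct. Its dimension is then asymptotic to $2\sigma m^{n+2}/(n+2)!$. This contradicts (\ref{series}) and (\ref{growth}). \qed

The passage to the fundamental group follows Napier and Ramachandran.

\begin{corollary}
The map $\pi_1(X)\to\pi_1(V)$ is surjective.
\end{corollary}
\proof Let $V'\to V$ be the connected covering, possibly infinite, belonging to the image. A tubular neighborhood of $X$ lifts to $V'$. By (\ref{G3}) and the identity theorem, every meromorphic function on $V'$ is a pullback from $V$.

On the other hand, by H\"ormander's $L^2$ estimates on the complete K\"ahler manifold $V'$, the sections of $K_{V'}+mH$ separate any two given points when $m$ is large; see \cite{NR}. So the covering has only one sheet. \qed

\begin{corollary}
If $Z$ is irreducible and $f:Z\to V$ is proper and surjective, then $f^{-1}(X)$ is connected.
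\end{corollary}
\proof After normalization and Stein factorization, $Z$ is normal and $f$ is finite. Suppose $f^{-1}(X)$ is disconnected. For a small connected neighborhood $U$ of $X$, the set $f^{-1}(U)$ is then a disjoint union of nonempty open sets $U_1$ and $U_2$, each of positive degree over $U$.

Let $g$ generate ${\mathbb C}(Z)$ over ${\mathbb C}(V)$. Its characteristic polynomial for $U_1\to U$ has coefficients in ${\mathbb C}(V)$ by (\ref{G3}). It annihilates $g$ and has degree less than $\deg f$, which is impossible. \qed

\begin{corollary}
$X\cdot Y\cdot H^{n-2}\ge\delta\,dd'/\sigma$, where $d'=Y\cdot H^n$.
\end{corollary}
\proof Choose $W$ general for both $X$ and $Y$, and let $T=Y\cap W$. By (\ref{HR}) and (\ref{growth}), $p_S^2\le(1-\delta)d^2/\sigma$ and $p_T^2\le(1-\delta)d'^2/\sigma$. The Cauchy--Schwarz inequality for primitive $(2,2)$-classes gives
$$S\cdot T=\frac{dd'}\sigma+p_S\cdot p_T\ge\delta\,\frac{dd'}\sigma .$$
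\qed

This completes the proof of (\ref{main}). We also obtain Grothendieck's Lefschetz condition.

\begin{corollary}\label{lef}
Let $G$ be a vector bundle on $V$. Every section of $G$ on the formal completion along $X$ extends uniquely to $V$.
\end{corollary}
\proof Embedding $G$ as a subbundle of some $\sO(m)^{\oplus r}$, we may assume $G=\sO(m)$. By (\ref{G3}) a formal section is rational, and by faithful flatness of completion it is regular along $X$. Its polar divisor misses $X$. That divisor is therefore zero, since $V$ has Picard number one. Uniqueness is clear. \qed

\begin{remark}\label{examples}
Each hypothesis of (\ref{main}) is needed.
\begin{enumerate}
\item Let $V=C\times\PP^3$ with $C$ a curve of positive genus. Smooth surfaces in the fibers over $C$ have arbitrarily large degree and violate all four conclusions.
\item Let $V$ be an abelian threefold of Picard number one and $V'\to V$ a nontrivial isogeny. A general complete intersection curve of large degree in $V'$ embeds in $V$, and its fundamental group does not generate $\pi_1(V)$. So $n\ge2$ is necessary.
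\item A smooth quadric fourfold contains disjoint planes, so the degree must be large.
\end{enumerate}
\end{remark}

\noindent{\bf Question} {\it Suppose that $n\ge3$. Is $\pi_1(X)\to\pi_1(V)$ also injective when the degree of $X$ is large?}

\end{document}
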